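\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Dist}{\operatorname{Dist}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}

\title[Almost homogeneous spaces, unique tangents, and manifolds]
{Almost homogeneous metric spaces, unique tangents, and manifolds}
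\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete, doubling, linearly connected metric space is a topological manifold as soon as, at every small scale, it looks almost the same at all of its points.
The admissible error depends only on the doubling and connectivity constants, and no model space is prescribed.
This is a stable version of the Montgomery-Zippin theorem on homogeneous spaces.
The proof also shows that the topological Reifenberg theorem holds with any proper metric space in place of $\R^n$.
As an application, a proper metric space with unique tangents is a manifold on a dense open set, and it is a manifold everywhere if its tangents are uniformly close.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homogeneity and flatness are two classical reasons for a metric space to be a manifold.
By the solution of Hilbert's fifth problem, a locally compact, connected, locally connected metric space of finite dimension with a transitive isometry group is a quotient of a Lie group, \cite{MZ}.
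This fact underlies Gromov's theorem on polynomial growth and the metric characterizations of subFinsler geometries, \cite{Gromov,Ber,LD15}.
By Reifenberg's theorem, in the intrinsic form of Cheeger and Colding, a complete metric space that is close to $\R^n$ at all points and all small scales is a manifold, \cite{Rei,CC,DT}.
The first result needs no model, but it tolerates no error.
The second tolerates an error, but it needs the Euclidean model.

Our main result has neither restriction.
We write $\lam X$ for the space $(X,\lam d)$ and $\Dist$ for the pointed Gromov-Hausdorff distance.
A space is \emph{$L$-doubling} if every closed ball is covered by $L$ closed balls of half the radius.
It is \emph{$L$-linearly connected} if any two points $x,y$ lie in a continuum of diameter at most $Ld(x,y)$, as is the case in a geodesic space.

\begin{theorem}\label{thm:main}
For every $L\ge1$ there is $\eps>0$ with the following property.
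Let $X$ be a complete, $L$-doubling, $L$-linearly connected metric space. Assume that, for some $\lam_0>0$,
\begin{equation}\label{eq:almosthom}
 \Dist\big((\lam X,x),(\lam X,y)\big)<\eps,\qquad\text{for all }x,y\in X\text{ and all }\lam\ge\lam_0 .
\end{equation}
Then $X$ is a topological manifold.
Moreover, $X$ has a smooth atlas of bi-H\"older charts, and its linearly controlled dimension equals its topological dimension.
\end{theorem}

Condition \eqref{eq:almosthom} compares different points at the same scale.
Nothing is assumed about how $\lam X$ changes with $\lam$.
In particular, the tangents need not be unique, and the dimension that is visible may change from one scale to another.
Example \ref{ex:needed} shows that neither doubling nor linear connectedness can be dropped.
By Example \ref{ex:horn}, it is not enough that $X$ be close to some homogeneous space at each point and scale.
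\\

We now turn to tangents.
We say that $X$ has a \emph{unique tangent} at $x$ if $(\lam X,x)$ converges, as $\lam\to\infty$, to a proper pointed space $T_xX$.
Le Donne proved in \cite{LD11b} that, in the presence of a doubling measure, unique tangents are homogeneous almost everywhere.
Le Donne and Rajala considered in \cite{LDR} the case where the convergence is uniform, which is the case of \emph{uniformly close tangents}.
They showed that all tangents are then homogeneous and that they control the Assouad and Nagata dimensions of $X$.
Connected homogeneous spaces with dilations are Lie groups, \cite{LDNG}.
None of these results describes the local topology of $X$ itself.

Le Donne and Rajala proposed to study Reifenberg flat spaces in which $\R^n$ is replaced by an arbitrary doubling model $Y$, and asked which properties pass from $Y$ to $X$.
Our next theorem says that the local topology always does.

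\begin{theorem}\label{thm:model}
For every pointed proper metric space $Y$ there is $\eps>0$ with the following property.
Let $X$ be a proper metric space and let $U\subset X$ be open and nonempty. Assume that, for some $\lam_0>0$,
\[
 \Dist\big((\lam X,x),Y\big)<\eps,\qquad\text{for all }x\in U\text{ and all }\lam\ge\lam_0 .
\]
Then $U$ and $Y$ are topological manifolds of the same dimension.
\end{theorem}

If $Y$ is not homogeneous or does not admit dilations, then for small $\eps$ there is no such $X$.
The remaining models include all Carnot groups and their snowflakes.
For $Y=\R^n$, Cheeger and Colding obtain in addition H\"older exponents close to one.
For Euclidean charts this is impossible in our setting, already when $X$ is the Heisenberg group.

Theorem \ref{thm:model} leads to the following structure theorem, which assumes no measure, no doubling condition, and no connectivity.
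A \emph{manifold point} is a point with a neighborhood homeomorphic to some $\R^n$.

\begin{theorem}\label{thm:tangents}
Let $X$ be a proper metric space.
\begin{itemize}
\item[(i)] The points at which $X$ has a unique tangent, but which are not manifold points, form a meager set.
In particular, if $X$ has a unique tangent at every point, then the manifold points form a dense open set.
\item[(ii)] If $X$ has a unique tangent at every point and the convergence is uniform on compact sets, then every $x\in X$ is a manifold point, of dimension $\dim T_xX$.
\end{itemize}
\end{theorem}

For Alexandrov spaces the density of manifold points goes back to \cite{BGP}. By (i), it follows from the uniqueness of tangents alone.
In the other direction, in a proper space without manifold points, such as the one in \cite{HH}, the tangent fails to be unique at a generic point.

Another application concerns biLipschitz homogeneous spaces, see \cite{LD11a} for this topic.

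\begin{corollary}\label{cor:bilip}
For every $L\ge1$ there is $\eps>0$ with the following property.
Let $X$ be complete, $L$-doubling and $L$-linearly connected.
Assume that any two points of $X$ correspond under a $(1+\eps)$-biLipschitz homeomorphism between neighborhoods of them.
Then $X$ is a topological manifold.
\end{corollary}

Let us describe the proof and its sources.
As in \cite{CC}, we approximate $X$ by a smooth manifold at each scale and pass to a limit.
The new difficulty is that the homogeneous spaces that occur form a large family, along which the isometry group and the dimension jump.
We therefore construct the manifolds, and the maps between them, by formulas that commute with isometries and depend continuously on the space.
On a homogeneous space the resulting maps are equivariant, and we show that this forces them to be submersions.
Being a submersion is an open condition, so it persists for almost homogeneous spaces.

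Mapping a space into $L^2$ through a kernel follows the proof of Fukaya's fibration theorem \cite{Fuk}.
Our way of fitting a submanifold to an almost flat measure is of the kind used in \cite{FMN}; see also \cite{FIKLN}.
The commutator argument in Lemma \ref{lma:orbits} is in the spirit of the Zassenhaus lemma.
Spaces that are almost homogeneous in a different sense, namely that have an almost transitive discrete group of exact isometries, are studied in \cite{Gel,Zam}.
\\

Section \ref{sec:preli} collects the facts that we need on Gromov-Hausdorff convergence and on homogeneous spaces, and it constructs almost invariant measures.
In Section \ref{sec:smoothing} we build the smooth approximation at a single scale.
In Section \ref{sec:manifold} we connect consecutive scales and prove Theorem \ref{thm:family}, from which all the results above follow.
Theorem \ref{thm:main} is deduced at the end of that section, and the other statements in Section \ref{sec:applications}.

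\section{Preliminaries}\label{sec:preli}

\subsection{Gromov-Hausdorff distances}
We denote by $B(x,r)$ and $\bar B(x,r)$ the open and closed balls, and by $B(A,r)$ the open $r$-neighborhood of a set $A$.
A space is \emph{proper} if its closed balls are compact.

We use the distance of \cite[Section 2.3]{LDR}.
Thus $\Dist((X,x),(Y,y))$ is the minimum of $1/2$ and of the infimum of those $\eps>0$ for which the two distances extend to a semidistance on $X\sqcup Y$ with
\[
 d(x,y)\le\eps,\qquad B_X(x,1/\eps)\subset B(Y,\eps),\qquad B_Y(y,1/\eps)\subset B(X,\eps).
\]
It metrizes the pointed Gromov-Hausdorff convergence of isometry classes of proper spaces. It satisfies $\Dist((X,x),(X,x'))\le d(x,x')$.

We need two variants.
For \emph{doubly pointed} spaces $(X,x,x')$ and $(Y,y,y')$ we add the requirement $d(x',y')\le\eps$.
For pointed proper spaces with a Radon measure, we fix a distance $\Dist_m$ that metrizes the measured convergence, see \cite{Khe}.
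This is the convergence in which, after placing all the spaces in a common one, the measures also converge against continuous functions with bounded support.

The linearly controlled dimension $\dim_{LC}X$ is the least $n$ for which there is $c>0$ with the following property.
For all small $s>0$, the space $X$ is covered by $n+1$ families of sets of diameter at most $s$, and distinct sets in the same family are at distance at least $cs$.
It is not smaller than the topological dimension, \cite[Theorem 2.2]{LS}.
We use the following fact from \cite[Lemma 2.10]{LDR}: if all balls of some fixed radius are uniformly biLipschitz to subsets of $\R^n$, then $\dim_{LC}X\le n$.

\subsection{Homogeneous spaces}
Let $\cM_L$ be the set of pointed, complete, $L$-doubling, $L$-linearly connected spaces.
It is invariant under dilations, and it is compact by Gromov's compactness theorem.
Let $\cH_L\subset\cM_L$ consist of the \emph{homogeneous} spaces, that is, those with a transitive isometry group.
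Their base point is denoted by $o$ and is usually omitted.

The members of $\cH_L$ are connected, locally connected, locally compact and finite dimensional.
Hence the following theorem applies to them, see \cite[Section 6.3]{MZ} and also \cite{LD15}.

\begin{theorem}[Montgomery-Zippin]\label{thm:MZ}
Let $Y$ be a connected, locally connected, locally compact, homogeneous metric space of finite topological dimension.
Then $\Isom(Y)$ is a Lie group. Consequently $Y$ is a smooth manifold, and it has a Riemannian metric that is invariant under $\Isom(Y)$.
\end{theorem}

\begin{lemma}\label{lma:nearhom}
The set $\cH_L$ is compact.
Moreover, for every $\eps>0$ there is $\eps'>0$ with the following property.
If $(X,o)\in\cM_L$ and $\Dist((X,x),(X,o))<\eps'$ for all $x\in B(o,1/\eps')$, then $(X,o)$ is at distance less than $\eps$ from a member of $\cH_L$.
\end{lemma}

\begin{proof}
Let $(X_i,o_i)\to(Y,o)$ satisfy the assumption with $\eps_i'\to0$.
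Every $y\in Y$ is a limit of points $x_i\in X_i$, so $(Y,y)=\lim(X_i,x_i)$ is isometric to $(Y,o)$.
Thus $Y\in\cH_L$. Both claims follow from the compactness of $\cM_L$.
\end{proof}

A \emph{$t$-chain} is a finite sequence of points in which consecutive points are at distance at most $t$.

\begin{lemma}\label{lma:chains}
Let $U$ be an open subset of a proper space.
Assume that any $x,y\in U$ with $r=d(x,y)<r_0$ are joined by an $r/2$-chain in $\bar B(x,Rr)$.
Then they lie in a continuum contained in $\bar B(x,2Rr)$, provided this ball is contained in $U$.
In particular, $U$ is locally connected.
\end{lemma}

\begin{proof}
Apply the assumption to consecutive points of the chain, and repeat.
The closure of the union of all the chains is a compact subset of $\bar B(x,2Rr)$.
Any two of its points are joined inside it by $t$-chains for all $t>0$, so it is connected.
\end{proof}

\begin{lemma}\label{lma:selfsimilar}
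Let $Y$ be proper and homogeneous, and assume that $\lam Y$ is isometric to $Y$ for all $\lam>0$. Then $Y\in\cH_L$ for some $L$.
\end{lemma}

\begin{proof}
All balls in $Y$ are similar to one compact ball, so $Y$ is doubling.
Let $\tau(x,y)$ be the infimum of those $t$ for which $x$ and $y$ are joined by a $t$-chain.
Then $\tau\le d$, and $\tau$ satisfies the ultrametric inequality.

Suppose that $\tau$ does not vanish identically. By scaling, there is a bounded family of points $y_s$, $s\in[1/2,1]$, with $\tau(o,y_s)=s$.
For $s\ne s'$ we get $d(y_s,y_{s'})\ge\tau(y_s,y_{s'})=\max\{s,s'\}\ge1/2$, which contradicts properness.

So $\tau=0$. By compactness, there is $R$ such that every point of $\bar B(o,1)$ is joined to $o$ by a $1/2$-chain in $\bar B(o,R)$.
By homogeneity and scaling, Lemma \ref{lma:chains} applies to all pairs of points.
\end{proof}

\subsection{Almost invariant measures}
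For $Y\in\cH_L$ the group $\Isom(Y)$ acts transitively with compact stabilizers, so $Y$ carries an invariant Radon measure $\mu_Y$.
We normalize it by $\int(1-d(o,\cdot))_+\,d\mu_Y=1$.
When we write $\Dist_m(\cdot,Y)$, the space $Y$ is equipped with $\mu_Y$.
By Christensen's theorem \cite[Theorem 3.4]{Mat}, $\mu_Y$ is, up to a factor, the only nonzero Radon measure for which the measure of a ball does not depend on its center.

\begin{lemma}\label{lma:haar}
If $Y_i\to Y$ in $\cH_L$, then $\Dist_m(Y_i,Y)\to0$.
\end{lemma}

\begin{proof}
Balls of radius $1/2$ in $Y_i$ have measure at most $2$. By the doubling property, the measures $\mu_{Y_i}$ are uniformly bounded on balls of any given radius.
Let $\mu$ be the limit of a subsequence.
For every continuous $u$ with compact support, $\int u(d(y,\cdot))\,d\mu$ does not depend on $y$, and the normalization passes to the limit. Hence $\mu=\mu_Y$.
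\end{proof}

\begin{lemma}\label{lma:measure}
For all $L\ge 1$ and $\eta>0$ there is $\eps>0$ with the following property.
Let $X$ be proper, $U\subset X$, and $Y\in\cH_L$. Assume that $\Dist((X,x),Y)<\eps$ for all $x\in U$.
Then there is a Radon measure $\mu$ on $X$ such that
\[
 \Dist_m((X,x,\mu),Y)<\eta,\qquad\text{whenever }B(x,1/\eps)\subset U.
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{lma:nearhom} and \ref{lma:haar}, we can fix $t\in(0,1)$ such that, for all $Y\in\cH_L$, moving the mass of $\mu_Y$ by distances at most $2t$ changes $Y$ by less than $\eta/2$ in $\Dist_m$.

Let $Z\subset X$ be a maximal $t$-separated set. Let $\{\psi_z\}_{z\in Z}$ be the partition of unity obtained by normalizing the functions $(2t-d(z,\cdot))_+$.
For $z\in Z\cap U$, take an extension of the distances that witnesses $\Dist((X,z),Y)<\eps$. Choose a Borel map $e_z\colon B_Y(o,1/\eps)\to X$ that moves points by less than $2\eps$ in this extension. Set
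\[
 \mu:=\sum_{z\in Z\cap U}\Big(\int\psi_z\circ e_z\,d\mu_Y\Big)\,\delta_z .
\]

Suppose that the conclusion fails for data $X_i,U_i,Y_i,x_i$ with $\eps_i\to0$.
Along a subsequence, $Y_i$ and $(X_i,x_i)$ converge to the same $Y\in\cH_L$, and the sets $Z_i$ converge to a $t$-separated set $Z\subset Y$.
If $z_i\in Z_i$ converge to $z\in Z$, then every limit of the maps $e_{z_i}$ is an isometry of $Y$.
By Lemma \ref{lma:haar} and the invariance of $\mu_Y$, the mass at $z_i$ converges to $\int\psi_z\,d\mu_Y$.
So $\mu_i$ converges to $\sum_z(\int\psi_z\,d\mu_Y)\delta_z$.
This measure is obtained from $\mu_Y$ by moving mass by at most $2t$, a contradiction.
\end{proof}

\section{Smoothing at a single scale}\label{sec:smoothing}

\subsection{Flat maps into Hilbert spaces}
Fix a smooth function $\theta\colon\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and vanishes on $[4,\infty)$.
Let $(S,\mu)$ be a measure space, let $H$ be a separable real Hilbert space, and let $F\colon S\to H$ be measurable.
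For $p\in H$, let $\mu^p$ be the probability measure proportional to $\theta(|F-p|^2)\mu$, whenever this makes sense.
Consider the local mean and the local covariance
\[
 m(p):=\int F\,d\mu^p,\qquad \Sigma(p):=\int(F-m(p))\otimes(F-m(p))\,d\mu^p .
\]
Given $n$, let $\Pi(p)$ be the spectral projection of $\Sigma(p)$ associated with its $n$ largest eigenvalues.
Our manifolds will be defined by the equation
\begin{equation}\label{eq:ridge}
 (I-\Pi(p))(p-m(p))=0 .
\end{equation}
Its solutions lie in the closed span of $F(S)$, so they do not change if $H$ is enlarged.

\begin{definition}
The map $F$ is \emph{$(n,\delta)$-flat at $s\in S$} if there is an affine $n$-plane $V$ through $a:=F(s)$ such that, with $\nu:=F_*\mu$,
\begin{itemize}
\item[(F1)] $F(S)\cap B(a,10)\subset B(V,\delta)$;
\item[(F2)] $0<\nu(B(a,10))<\infty$, and $\nu(B(v,1/10))\ge200^{-n-1}\nu(B(a,10))$ for all $v\in V\cap B(a,5)$.
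\end{itemize}
\end{definition}

We denote by $\Pi_V$ the orthogonal projection onto the direction of $V$, and we set $\Pi_V^\perp=I-\Pi_V$.

\begin{lemma}\label{lma:flat}
For every $n$ there is $\delta(n)>0$ such that the following holds whenever $F$ is $(n,\delta(n))$-flat at $s$.
All bounds depend only on $n$ and on the order of the derivative.
\begin{itemize}
\item[(i)] On $\Omega:=B(a,4)\cap B(V,1/2)$ the maps $m$, $\Sigma$, $\Pi$ are smooth with bounded derivatives. The same holds for $p\mapsto\mu^p$, with respect to the total variation norm.
\item[(ii)] The solutions of \eqref{eq:ridge} of the form $v+w$, with $v\in V\cap B(a,3)$, $w\perp V$ and $|w|<1/2$, form the graph $\Gamma_s$ of a smooth map $w=u(v)$.
The derivatives of $u$ are bounded, and $|u|,|Du|,|D^2u|\le1/100$.
Moreover, $\Gamma_s\subset B(F(S),1/4)$.
\item[(iii)] The nearest point projection $P$ onto $\Gamma_s$ is smooth on $B(a,1/20)$. It maps this ball into $B(a,1/8)$, and $|DP-\Pi_V|\le1/10$.
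\end{itemize}
\end{lemma}

\begin{proof}
Assume that $F$ is $(n,\delta)$-flat. We write $O(\delta)$ for a map on $\Omega$ that is bounded by a constant times $\delta$, together with each of its derivatives.

Let $p\in\Omega$ and let $v_0$ be the nearest point of $V$.
The weight $\theta(|\cdot-p|^2)$ is supported in $B(a,10)$. It equals $1$ on $B(v,1/10)$ for all $v\in V$ with $|v-v_0|\le3/10$.
By (F2), its $\nu$-integral is comparable to $\nu(B(a,10))$. This gives the bounds for $\mu^p$, $m$ and $\Sigma$.
For a unit vector $e$ parallel to $V$, the two balls $B(v_0\pm\frac3{10}e,\frac1{10})$ each carry a definite part of $F_*\mu^p$. Hence $\langle\Sigma(p)e,e\rangle\ge c(n)>0$.

By (F1),
\[
 \Pi_V^\perp(m-a)=O(\delta)\qquad\text{and}\qquad\Sigma-\Pi_V\Sigma\Pi_V=O(\delta).
\]
The operator $\Pi_V\Sigma\Pi_V$ has $n$ eigenvalues that are at least $c(n)$, with spectral projection $\Pi_V$, and the rest of its spectrum is $0$.
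For small $\delta$, integrating the resolvents over a fixed contour shows that $\Pi$ is smooth and that $\Pi=\Pi_V+O(\delta)$. This proves (i).

Since $|\Pi(p)-\Pi_V|<1$, the projection $\Pi_V^\perp$ is injective on the kernel of $\Pi(p)$.
So applying $\Pi_V^\perp$ to \eqref{eq:ridge} gives an equivalent equation. For $p=v+w$ it reads
\begin{equation}\label{eq:fixed}
 w=\Pi_V^\perp(m(p)-a)+\Pi_V^\perp(\Pi(p)-\Pi_V)(p-m(p)).
\end{equation}
The right-hand side is $O(\delta)$.
The contraction principle and the implicit function theorem give a unique solution $w=u(v)$, and $u=O(\delta)$.
The last claim in (ii) follows from (F2).

For $q\in B(a,1/20)$, the function $v\mapsto|q-v-u(v)|^2$ is strictly convex, and its minimum is at most $(1/20+1/100)^2$. Then (iii) follows from the implicit function theorem.
\end{proof}

From now on, \emph{$n$-flat} means $(n,\delta(n))$-flat.
If $F$ is $n$-flat at every point of $U\subset S$, we define
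\[
 W(F,U):=\{p\in B(F(U),1/4)\,:\,p\text{ solves }\eqref{eq:ridge}\}.
\]
By (F1) and Lemma \ref{lma:flat}, the set $W=W(F,U)$ satisfies
\begin{equation}\label{eq:graph}
 \Gamma_s\cap B(F(s),1/4)\subset W\qquad\text{and}\qquad W\cap B(F(s),2)\subset\Gamma_s,\qquad\text{for all }s\in U.
\end{equation}
Hence $W$ is a smooth $n$-dimensional submanifold of $H$. The maps in Lemma \ref{lma:flat}(iii) are restrictions of the nearest point projection onto $W$, which we also call $P$.

\subsection{Kernels}
A \emph{kernel} is a bounded, uniformly continuous function $\kappa\ge0$ on the space of doubly pointed proper metric spaces, such that $\kappa(X,x,z)=0$ whenever $d(x,z)\ge1$.
Given a kernel and a Radon measure $\mu$ on a proper space $X$, we obtain a continuous map
\[
 F\colon X\to L^2(\mu),\qquad F(x):=\kappa(X,x,\cdot).
\]
If $d(x,x')\ge2$, then $F(x)$ and $F(x')$ are orthogonal. Therefore, if $|F(x)|>10$,
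\begin{equation}\label{eq:K1}
 |F(x)-F(x')|<10\quad\Longrightarrow\quad d(x,x')<2 .
\end{equation}

The next lemma says that the whole construction depends continuously on the space.

\begin{lemma}\label{lma:converge}
Let $\kappa$ be a kernel and let $\Dist_m((X_i,x_i,\mu_i),Y)\to0$, with $Y\in\cH_L$. Let $F_i$ and $F$ be the associated maps.
Then the $L^2$ spaces of the balls of some radius $R\ge10$ around the base points embed isometrically into one Hilbert space, in such a way that
\[
 F_i(x_i')\to F(y),\qquad\text{whenever }x_i'\to y\in B(o,5).
\]
If moreover $|F(o)|>10$ and $F$ is $n$-flat at $o$, then $m_i,\Sigma_i,\Pi_i$ converge to $m,\Sigma,\Pi$ uniformly on $\Omega$, with all derivatives.
Consequently, near $F(o)$, the solution sets of \eqref{eq:ridge} converge smoothly as graphs over $V$, and so do the nearest point projections onto them.
\end{lemma}

\begin{proof}
Place the spaces in a common one, and choose $R$ so that the sphere of radius $R$ is $\mu_Y$-null.
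The normalized restrictions of the measures to the $R$-balls converge weakly.
By Skorokhod's theorem, they are the laws of random variables $\xi_i$ and $\xi$ on one probability space, with $\xi_i\to\xi$ almost surely.
Composing with $\xi_i$, and multiplying by the square root of the mass of the ball, gives the isometric embeddings.
If $x_i'\to y$, then $\kappa(X_i,x_i',\xi_i)\to\kappa(Y,y,\xi)$ almost surely and boundedly. This is the first claim.

By \eqref{eq:K1}, for $p\in\Omega$ and large $i$, only points of $B(x_i,2)$ contribute to $\mu_i^p$.
The integrands that define $m$, $\Sigma$ and their derivatives are bounded Lipschitz functions of the value of $F$, uniformly in $p\in\Omega$.
Since $F_i(\xi_i)\to F(\xi)$ almost surely where it matters, the integrals converge uniformly in $p$.
The convergence of $\Pi_i$ follows from the contour integral. That of the graphs follows from \eqref{eq:fixed}, and that of the projections from the implicit function theorem.
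\end{proof}

\begin{lemma}\label{lma:kernel}
Let $Y_0\in\cH_L$ have dimension $n$.
There are a kernel $\kappa$, a number $\rho>0$, and a function $\omega$ with $\omega(t)\to0$ as $t\to0$, such that the following holds.
If $\Dist_m((X,x,\mu),Y_0)<\rho$, then $F$ is $n$-flat at $x$, we have $|F(x)|>10$, and
\begin{equation}\label{eq:K2}
 |F(x)-F(x')|\le\omega(t),\qquad\text{whenever }d(x,x')\le t\le1 .
\end{equation}
Moreover, for $X=Y_0$ the map $P\circ F\colon Y_0\to W(F,Y_0)$ is a local diffeomorphism.
\end{lemma}

\begin{proof}
Let $d_R$ be the distance of an invariant Riemannian metric on $Y_0$, given by Theorem \ref{thm:MZ}. Then $\mu_{Y_0}$ is a multiple of the Riemannian volume.
Take $s_0>0$ below the injectivity radius, and so small that $d_R\le s_0$ implies $d<1/2$.
Let $\psi$ be a smooth function with $\psi'<0$ on $[0,s_0^2)$ and $\psi=0$ on $[s_0^2,\infty)$. For $T>0$ set
\[
 k(y,z):=T\psi(d_R(y,z)^2),\qquad F_0(y):=k(y,\cdot)\in L^2(\mu_{Y_0}).
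\]
The map $F_0$ is a smooth immersion. It is injective, because $y$ is the only maximum point of $k(y,\cdot)$.

Let $T\to\infty$. Then $|F_0(o)|\to\infty$. By \eqref{eq:K1} and compactness, the preimage of $B(F_0(o),11)$ shrinks to $o$.
So in this ball the image of $F_0$ becomes $C^1$-close to its tangent plane, and the image measure becomes close to a multiple of the Lebesgue measure on that plane.
We fix $T$ so large that $|F_0(o)|>10$ and that $F_0$ is $n$-flat at $o$ with room to spare: (F1) holds with $\delta(n)/2$, the inequality in (F2) is strict, and both hold with closed balls of radii $10$ and $5$.
We may take $V$ to be spanned by $F_0(o)$ and $n$ further points of the image, and to make an angle less than $1/10$ with the tangent plane.
By Lemma \ref{lma:flat}(iii) and homogeneity, $P\circ F_0$ is a local diffeomorphism.

Since $k$ is invariant under isometries, $k(y,z)$ depends only on the isometry class of $(Y_0,y,z)$.
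It is therefore a continuous function on the compact set of those classes with $d(y,z)\le1$.
Extend it to a bounded, nonnegative, uniformly continuous function on all doubly pointed proper spaces, \cite{McS}.
Then multiply by a Lipschitz cutoff function of $d(x,z)$ that equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$.
This is our kernel $\kappa$. On $Y_0$ it gives $F=F_0$.

Let $(X_i,x_i,\mu_i)\to Y_0$. By Lemma \ref{lma:converge}, $|F_i(x_i)|>10$ for large $i$, so \eqref{eq:K1} applies.
Approximate the $n+1$ points that span $V$ by points of $F_i(X_i)$, one of them being $F_i(x_i)$. We get planes $V_i\to V$.
The image measures converge weakly near $F_0(o)$. Because of the room that we left, (F1) and (F2) hold for $F_i$ and $V_i$ when $i$ is large.
This proves the existence of $\rho$.
We may also assume that $\mu(B(x,2))$ is uniformly bounded. Then \eqref{eq:K2} follows from the uniform continuity of $\kappa$.
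\end{proof}

\subsection{Transitivity}
Let $Y_0,\kappa,\rho$ be as in Lemma \ref{lma:kernel}, and let $Y\in\cH_L$ satisfy $\Dist_m(Y,Y_0)<\rho$.
Then $F\colon Y\to L^2(\mu_Y)$ is $n$-flat at every point. We set $W(Y):=W(F,Y)$ and $\varphi:=P\circ F$.

By Lemma \ref{lma:flat}(ii), the manifold $W(Y)$ contains all the graphs $\Gamma_y$. So it is complete, and it has uniform bounds on the injectivity radius and on all derivatives of the curvature.
It is connected, because $\varphi(Y)$ is connected and meets each $\Gamma_y$.
The group $\Isom(Y)$ acts on $L^2(\mu_Y)$ by linear isometries, and $F,m,\Sigma,\Pi,P$ are equivariant.
Hence $\Isom(Y)$ acts on $W(Y)$ by Riemannian isometries, and the action is proper by \eqref{eq:K1}.

\begin{proposition}\label{prop:transitive}
If $\rho$ is small enough, then $\Isom(Y)$ acts transitively on $W(Y)$, for every $Y\in\cH_L$ with $\Dist_m(Y,Y_0)<\rho$.
\end{proposition}

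Linear connectedness is essential here. For instance, a closed geodesic that winds almost densely in a flat torus is homogeneous for the restricted distance, and it is close to the torus.
We deduce the proposition from the following lemma.

\begin{lemma}\label{lma:orbits}
Let $(W_i,p_i)$ be complete connected Riemannian $n$-manifolds that converge smoothly to $(W,p)$.
Let $G_i\subset\Isom(W_i)$ be closed subgroups, and set $O_i:=G_ip_i$.
Let $C_i(s)$ be the path component of $p_i$ in $O_i\cap B(p_i,s)$.
Assume that for every $s>0$ there is $s'>0$ such that
\begin{equation}\label{eq:dense}
 \sup_{q\in B(p_i,s')}\dist(q,C_i(s))\to0,\qquad\text{as }i\to\infty .
\end{equation}
Then $G_i$ is transitive for all large $i$.
\end{lemma}

\begin{proof}
Each $O_i$ is a closed submanifold. If the claim fails, we may assume that all $O_i$ have the same dimension $k<n$.
Passing to a subsequence, we may also assume the following.
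\begin{itemize}
\item The planes $T_{p_i}O_i$ converge to a $k$-plane $E\subset T_pW$.
\item The groups $G_i$ converge to a closed subgroup $G\subset\Isom(W)$, see \cite{FY}. By \eqref{eq:dense} the closed orbit $Gp$ is open, so $G$ is transitive.
\item The Lie algebras $\fg_i$ of $G_i$ converge to a space $\fg$ of Killing fields on $W$, of the same dimension. Here Killing fields are normed by their $1$-jet at the base point. Since they solve a linear second order equation, convergence of the jets gives smooth convergence.
\end{itemize}
Note that $\xi(p)\in E$ for all $\xi\in\fg$. The space $\fg$ may be smaller than the Lie algebra of $G$.

Fix orthonormal frames $f_i$ at $p_i$ that converge to a frame $f$ at $p$.
For small $r>0$, the map $\xi\mapsto\exp(\xi)f$ embeds the closed $r$-ball of $\fg$ into the frame bundle.
The corresponding maps for $\fg_i$ converge smoothly to it.
So, for large $i$, the exponential of the open $r$-ball of $\fg_i$ is an open subset of $G_i$, and its boundary points move $f_i$ by at least some $r'>0$ independent of $i$. We conclude that
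\begin{equation}\label{eq:plaque}
 \begin{array}{l}
 \text{a path in $G_i$ that starts at the identity and moves $f_i$ by less than $r'$}\\
 \text{stays in the exponential of the $r$-ball of $\fg_i$.}
 \end{array}
\end{equation}

We claim that, if $q_i\in C_i(s_i)$ and $s_i\to0$ along a subsequence, then $T_{q_i}O_i\to E$.
Lift a path from $p_i$ to $q_i$ in $C_i(s_i)$ to a path $g_i(t)$ in $G_i$, $t\in[0,1]$, that starts at the identity.
All limits of the isometries $g_i(t)$ fix $p$, so they lie in a fixed compact group.
We may assume that $g_i(1)\to g$. It is enough to show that $dg(E)=E$.

Take $a\in G$ close to the identity, and $a_i\in G_i$ with $a_i\to a$. Consider the paths
\[
 c_i(t):=g_i(t)\,a_i\,g_i(t)^{-1}a_i^{-1}.
\]
They start at the identity. If $a$ is close enough to the identity and $i$ is large, they move $f_i$ by less than $r'$.
By \eqref{eq:plaque}, the commutator $gag^{-1}a^{-1}$ lies in the exponential of the closed $r$-ball of $\fg$.
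Now take $a=\exp(\tau\zeta)$, with $\zeta$ in the Lie algebra of $G$, and differentiate at $\tau=0$. We get $\operatorname{Ad}_g\zeta-\zeta\in\fg$.
Evaluating at $p$ gives
\[
 dg(\zeta(p))-\zeta(p)\in E.
\]
Since $G$ is transitive, $\zeta(p)$ is an arbitrary vector of $T_pW$. In particular $dg(E)=E$, and the claim is proved.

Take convergent coordinates centered at $p_i$, with values in $E\times E^\perp$.
By the claim, there is a product $Q=Q'\times Q''$ of balls of the same radius with the following property.
For all large $i$, along the component $C_i$ of $O_i\cap Q$ that contains the origin, the tangent planes are graphs over $E$ of slope at most $1/10$.
As $O_i$ is closed, the radii of $Q'$ lift to $C_i$. We obtain a $1/10$-Lipschitz graph over $Q'$ through the origin. It is open and closed in $C_i$, so it equals $C_i$.
Thus $C_i$ lies in the cone $\{(v,w):|w|\le|v|/10\}$.
Since $E^\perp\ne0$ and $C_i(s)\subset C_i$ for small $s$, this contradicts \eqref{eq:dense}.
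\end{proof}

\noindent
\textbf{Proof of Proposition \ref{prop:transitive}.}
Suppose that $Y_i\to Y_0$ in $\cH_L$ and that $\Isom(Y_i)$ is not transitive on $W_i:=W(Y_i)$.
Let $G_i$ be the image of $\Isom(Y_i)$ in $\Isom(W_i)$, which is closed by properness. Set $p_i:=\varphi_i(o)$, so that $O_i=\varphi_i(Y_i)$.
By the uniform bounds on the geometry, a subsequence of $(W_i,p_i)$ converges smoothly. It remains to check \eqref{eq:dense}.

Fix $s>0$. The space $Y_i$ is an $L$-linearly connected manifold. Hence each point of $B(o,t)$ is joined to $o$ by a path in $B(o,2Lt)$.
By \eqref{eq:K2}, we can choose $t>0$, independent of $i$, such that $\varphi_i(B(o,t))\subset C_i(s)$.
By Lemma \ref{lma:kernel}, the set $\varphi_0(B(o,t))$ is a neighborhood of $\varphi_0(o)$ in $W(Y_0)$.
By Lemma \ref{lma:converge}, near the base points $\varphi_i\to\varphi_0$, and $W_i\to W(Y_0)$ as graphs.
This gives \eqref{eq:dense}, and Lemma \ref{lma:orbits} yields a contradiction.
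\qed

\section{Almost homogeneous spaces are manifolds}\label{sec:manifold}

In this section we prove the following theorem. The model may depend on the scale in an arbitrary way, but not on the point.

\begin{theorem}\label{thm:family}
Let $\cF\subset\cH_L$ be compact. There is $\eps>0$ with the following property.
Let $X$ be a proper metric space and let $U\subset X$ be open.
Assume that for every $\lam\ge\lam_0$ there is $Y_\lam\in\cF$ such that
\begin{equation}\label{eq:hyp}
 \Dist((\lam X,x),Y_\lam)<\eps,\qquad\text{for all }x\in U .
\end{equation}
Let $U_0\subset U$ be a nonempty open set at positive distance from $X\setminus U$.
Then $U_0$ is a topological $n$-manifold, where $n$ is the dimension of a member of $\cF$.
Moreover, $U_0$ has a smooth atlas of bi-H\"older charts, and $\dim_{LC}U_0=n$.
\end{theorem}

Before the proof we show that the assumptions are needed.

\begin{example}\label{ex:needed}
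The product of $\R$ with $\{0,1\}^{\mathbb N}$, with the usual ultrametric on the second factor, is homogeneous and doubling.
The $\ell^2$-product of circles of lengths $2^{-j}$, $j\ge1$, is homogeneous, compact and geodesic.
Both spaces satisfy \eqref{eq:almosthom} for every $\eps$, and neither is a manifold.
\end{example}

\begin{example}\label{ex:horn}
Let $X=\{(t,v)\in[-1,1]\times\R^2:|v|=t^2\}$, with its length distance, and let $U=\{|t|<1/2\}$.
Away from the origin $X$ is a smooth surface. Near the origin it is a tube whose radius varies with slope tending to zero.
Hence, as $\lam\to\infty$, the spaces $(\lam X,x)$ approach, uniformly in $x\in U$, the compact family formed by the line, the flat cylinders and the plane.
The origin is not a manifold point. So $Y_\lam$ in \eqref{eq:hyp} cannot be allowed to depend on $x$.
\end{example}

\subsection{A tower of submersions}

\begin{proposition}\label{prop:tower}
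Let $\cF\subset\cH_L$ be compact. There are $\eps>0$, $\sigma\in(0,1)$ and $\Lambda\ge2$ such that the following holds under the assumptions of Theorem \ref{thm:family}.
Set $r_j:=\Lambda^{-j}$. For all large $j$ there are
\begin{itemize}
\item a Radon measure $\mu_j$ on $X$ and a continuous map $F_j\colon X\to L^2(\mu_j)$ that is $n_j$-flat at every point of $U_0$, where $n_j$ belongs to a fixed finite set of dimensions of members of $\cF$;
\item a smooth map $h_j\colon W_{j+1}\to W_j$, where $W_j:=W(F_j,U_0)$.
\end{itemize}
With the notation $D_j(x):=W_j\cap B(F_j(x),1/4)$, they satisfy, for all $x\in U_0$ and $x'\in X$:
\begin{itemize}
\item[(a)] if $|F_j(x)-F_j(x')|<10$, then $d(x,x')<2r_j$;
\item[(b)] if $d(x,x')\le2r_{j+1}$, then $|F_j(x)-F_j(x')|<1/20$;
\item[(c)] on $D_{j+1}(x)$ the map $h_j$ is $1/2$-Lipschitz and takes values in $B(F_j(x),1/8)$;
\item[(d)] at every point, the image under $Dh_j$ of the unit ball contains the ball of radius $\sigma$ in the tangent space of $W_j$.
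\end{itemize}
\end{proposition}

\begin{proof}
To each $Y_0\in\cF$ we associate a kernel and a radius $\rho(Y_0)$ that satisfy Lemma \ref{lma:kernel} and Proposition \ref{prop:transitive}.
By Lemma \ref{lma:haar}, the set $\cF$ is compact for $\Dist_m$. Cover it by finitely many balls with centers $Y^1,\dots,Y^N\in\cF$ and radii $\rho(Y^l)/3$.
Let $\omega$ be the maximum of the $N$ functions in \eqref{eq:K2}.
We shall choose first $\Lambda$, then a number $0<\eta<\min_l\rho(Y^l)/3$, and finally $\eps$ from Lemma \ref{lma:measure}.

By that lemma, for all large $j$ there is a measure $\mu_j$ with
\begin{equation}\label{eq:eta}
 \Dist_m\big((\Lambda^jX,x,\mu_j),Y_{\Lambda^j}\big)<\eta,\qquad\text{for all }x\in U_0 .
\end{equation}
Choose $l=l(j)$ such that $Y_{\Lambda^j}$ lies in the ball centered at $Y^l$.
Let $F_j$ be the map given by the kernel of $Y^l$ on the space $(\Lambda^jX,\mu_j)$, and set $n_j:=\dim Y^l$.
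By Lemma \ref{lma:kernel} and \eqref{eq:K1}, the map $F_j$ is $n_j$-flat on $U_0$ and (a) holds. Property (b) holds if $\omega(2/\Lambda)<1/20$.

Let $P_j$ be the nearest point projection onto $W_j$. Let $\mu_{j+1}^p$ be the probability measure proportional to $\theta(|F_{j+1}-p|^2)\mu_{j+1}$. We define
\begin{equation}\label{eq:h}
 b_j(p):=\int F_j\,d\mu_{j+1}^p,\qquad h_j(p):=P_j(b_j(p)).
\end{equation}
Let $x\in U_0$ and $p\in B(F_{j+1}(x),1/4)$.
By (a), the measure $\mu_{j+1}^p$ is concentrated on $B(x,2r_{j+1})$. There $|F_j-F_j(x)|\le\omega(2/\Lambda)$.
We write $b_j(p)-F_j(x)=\int(F_j-F_j(x))\,d\mu_{j+1}^p$ and use Lemma \ref{lma:flat}(i) to get
\[
 |b_j(p)-F_j(x)|\le\omega(2/\Lambda),\qquad |Db_j(p)|\le C\omega(2/\Lambda),
\]
where $C\ge1$ depends only on the dimensions of $Y^1,\dots,Y^N$.
Fix $\Lambda\ge2$ with $C\omega(2/\Lambda)<1/20$.
By Lemma \ref{lma:flat}(iii) and \eqref{eq:graph}, the map $h_j$ is well defined and smooth, it takes values in $W_j$, and (c) holds.

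It remains to show that (d) holds for some $\eta$ and $\sigma$.
If not, there is a sequence of counterexamples with $\eta_i\to0$ and $\sigma_i\to0$.
After rescaling, each of them consists of a space $X_i$, two measures $\mu_i$ and $\mu_i'$ for the consecutive scales, and a point $p_i$ at which (d) fails.
The point $p_i$ is within $1/4$ of the image of some $x_i\in X_i$.
We may assume that the two kernels do not depend on $i$.
By \eqref{eq:eta} and compactness, we may also assume that
\[
 (X_i,x_i,\mu_i)\to(Y,o,\mu_Y)\qquad\text{and}\qquad(\Lambda X_i,x_i,\mu_i')\to(\Lambda Y,o,\mu_{\Lambda Y}),
\]
in the same ambient space, where both $Y$ and $\Lambda Y$ belong to $\cF$.
Each of these two spaces is within $\rho(Y^l)/3$ of the center $Y^l$ of the corresponding kernel.

So $W(Y)$ and $W(\Lambda Y)$ are defined, and \eqref{eq:h} defines a smooth map $h\colon W(\Lambda Y)\to W(Y)$.
The group $\Isom(Y)=\Isom(\Lambda Y)$ preserves both kernels and both measures, so $h$ is equivariant.
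By Proposition \ref{prop:transitive}, this group is transitive on both manifolds.
Hence $h$ has constant rank and is surjective. By Sard's theorem, $h$ is a submersion.

Now apply Lemma \ref{lma:converge} at both scales.
Near the base points, the manifolds of the $i$-th counterexample converge smoothly to $W(\Lambda Y)$ and $W(Y)$, together with the projections.
The maps $b$ of \eqref{eq:h} converge with their derivatives, for the same reason as the maps $m$.
A subsequence of $p_i$ converges to a point $p\in W(\Lambda Y)$, and the differentials at $p_i$ converge to $Dh(p)$.
Since $Dh(p)$ is surjective, this contradicts $\sigma_i\to0$.
\end{proof}

\subsection{Passing to the limit}
\mbox{}\\[1mm]
\noindent
\textbf{Proof of Theorem \ref{thm:family}.}
Take $\eps<1/(100L)$ as in Proposition \ref{prop:tower}.

We first check that $U$ is locally connected. Let $x,y\in U$ with $0<r=d(x,y)\le1/\lam_0$.
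By \eqref{eq:hyp} with $\lam=1/r$, the point $y$ corresponds to a point of $Y_\lam$ within distance $1+2\eps$ of $o$.
That point is joined to $o$ by a $1/10$-chain of diameter at most $L(1+2\eps)$.
Going back to $X$, we get an $r/2$-chain from $x$ to $y$ in $\bar B(x,2Lr)$. So Lemma \ref{lma:chains} applies.

By (d), the maps $h_j$ are submersions. Hence the bounded sequence $n_j$ is nondecreasing.
From now on we only consider large $j$, for which $n_j$ equals a constant $n$. Then each $h_j$ is a local diffeomorphism.

Call \emph{thread} a sequence $p_j\in W_j$ with $h_j(p_{j+1})=p_j$.
Fix $x\in U_0$. By \eqref{eq:graph}, the sets $W_j\cap\bar B(F_j(x),1/8)$ are compact and nonempty. By (c), each of them is mapped into the previous one by a $1/2$-Lipschitz map.
Therefore there is exactly one thread with $p_j\in D_j(x)$ for all $j$.
We denote it by $\iota(x)=(\iota_j(x))_j$, and we note that $|\iota_j(x)-F_j(x)|\le1/8$.

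Let $x,x'\in U_0$. If $d(x,x')\le r_{l+1}$, then $\iota_l(x')\in D_l(x)$ by (b). So (c) gives
\begin{equation}\label{eq:upper}
 d(x,x')\le r_{l+1}\quad\Longrightarrow\quad|\iota_j(x)-\iota_j(x')|\le2^{j-l},\qquad\text{for all }j\le l .
\end{equation}
On the other hand, (a) gives
\begin{equation}\label{eq:lower}
 |\iota_j(x)-\iota_j(x')|\le9\quad\Longrightarrow\quad d(x,x')<2r_j .
\end{equation}
Thus $\iota$ is a topological embedding of $U_0$ into the inverse limit of the manifolds $W_j$.

Fix $x_0\in U_0$, and take $J$ so large that $\bar B(x_0,4r_J)\subset U_0$.
Let $D\subset D_J(x_0)$ be an open neighborhood of $\iota_J(x_0)$ that is a graph over a Euclidean ball.
For $j>J$ set $H_j:=h_J\circ\dots\circ h_{j-1}$.
If $p\in D_j(x)$ and $H_j(p)\in D$, then $H_j(p)\in D_J(x)\cap D_J(x_0)$. By (a),
\begin{equation}\label{eq:near}
 d(x,x_0)<2r_J .
\end{equation}

We claim that $H_j\colon H_j^{-1}(D)\to D$ is proper.
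Let $q_i\in D_j(x_i)$ be points whose images converge in $D$. By \eqref{eq:near}, we may assume that $x_i\to x\in\bar B(x_0,2r_J)$.
By \eqref{eq:graph}, for large $i$ the points $q_i$ lie in a compact part of the graph $\Gamma_x$ of $F_j$. So a subsequence converges to some $q\in\Gamma_x$.
By Lemma \ref{lma:flat}(ii), we have $|q-F_j(x')|<1/4$ for some $x'\in X$. By (a), $d(x,x')<2r_j$, so $x'\in U_0$.
Hence $q\in W_j$, and the claim follows.

A proper local diffeomorphism onto a ball is a trivial finite covering.
Therefore the space of threads with $p_J\in D$ is homeomorphic to $D\times Z$, where $Z$ is an inverse limit of finite sets. Under this homeomorphism $p_J$ is the first coordinate.

Every such thread is in the image of $\iota$.
Indeed, choose $x_l\in U_0$ with $p_l\in D_l(x_l)$. By \eqref{eq:near}, a subsequence of $x_l$ converges to some $x\in U_0$.
By (c), $|p_j-F_j(x_l)|\le1/8$ for all $l>j$. Since $F_j$ is continuous, $p_j\in D_j(x)$ for all $j$, so the thread is $\iota(x)$.

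We have shown that the open neighborhood $\iota_J^{-1}(D)$ of $x_0$ is homeomorphic to $D\times Z$.
It is locally connected, while $Z$ is compact and totally disconnected. So $Z$ is finite.
Hence $\iota_J$ maps an open neighborhood $N$ of $x_0$ homeomorphically onto $D$, and $U_0$ is a topological $n$-manifold.

These charts are smoothly compatible, because $\iota_j=h_j\circ\iota_{j+1}$ and $h_j$ is a local diffeomorphism.
They are H\"older continuous by \eqref{eq:upper}.
On $N$, the map $\iota_j$ is the composition of $\iota_J$ with a smooth inverse branch of $H_j$. By (d), this branch has derivative at most $\sigma^{J-j}$. Hence
\[
 |\iota_j(x)-\iota_j(x')|\le2\sigma^{J-j}|\iota_J(x)-\iota_J(x')|,\qquad\text{for all }x,x'\in N\text{ and }j\ge J.
\]
Together with \eqref{eq:lower}, this shows that the inverse of the chart is H\"older continuous.

Finally, let $S$ be the disjoint union of the sets $\iota_j(U_0)$.
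Give it the distance $\min\{|p-q|,1\}$ within each of these sets, and the distance $1$ between different ones.
By \eqref{eq:graph}, the balls of radius $1/2$ in $S$ are $2$-biLipschitz to subsets of $\R^n$. So $\dim_{LC}S\le n$.
Fix a cover of $S$ by $n+1$ families of sets of diameter less than $1$, such that distinct sets in the same family are at distance more than $2^{-l}$, for some $l$.
Pull it back by $\iota_j$. By \eqref{eq:lower}, we get a cover of $U_0$ by sets of diameter at most $2r_j$.
By \eqref{eq:upper}, distinct sets in the same family are at distance at least $\Lambda^{-l-1}r_j$.
As this holds for all large $j$, we have $\dim_{LC}U_0\le n$. The opposite inequality holds because $U_0$ is an $n$-manifold.
\qed\\

\noindent
\textbf{Proof of Theorem \ref{thm:main}.}
Let $\eps_0$ be given by Theorem \ref{thm:family} for $\cF=\cH_L$. Let $\eps\le\eps_0/2$ be given by Lemma \ref{lma:nearhom} for $\eps_0/2$.
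For later use, we only assume that \eqref{eq:almosthom} holds for $x,y$ in a nonempty open set $U\subset X$.

Fix $o\in U$. For large $\lam$, the ball of radius $1/\eps$ around $o$ in $\lam X$ is contained in $U$.
So $(\lam X,o)$ is within $\eps_0/2$ of some $Y_\lam\in\cH_L$.
By the triangle inequality, \eqref{eq:hyp} holds with $\eps_0$. By Theorem \ref{thm:family}, $U$ is a topological manifold.
When $U=X$ we may take $U_0=X$, and the remaining claims follow.
\qed

\section{Unique tangents and biLipschitz homogeneous spaces}\label{sec:applications}

\noindent
\textbf{Proof of Theorem \ref{thm:model}.}
If for some $\eps>0$ no pair $(X,U)$ satisfies the assumption, there is nothing to prove.
Otherwise, take such pairs $(X_i,U_i)$ with $\eps_i\to0$, and points $x_i\in U_i$.
Choose $\lam_i$ so large that $\lam_i/i$ exceeds the threshold $\lam_0$ of $X_i$, and that $B(x_i,i/\lam_i)\subset U_i$.
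Then $(\lam_iX_i,x_i)\to Y$.

Every $y\in Y$ is a limit of points $y_i\in U_i$, and $(\lam_iX_i,y_i)\to Y$ as well. So $Y$ is homogeneous.
For every $\lam>0$, the spaces $(\lam\lam_iX_i,x_i)$ converge both to $\lam Y$ and to $Y$. So $\lam Y$ is isometric to $Y$.
By Lemma \ref{lma:selfsimilar}, $Y\in\cH_L$ for some $L$, and $Y$ is a manifold by Theorem \ref{thm:MZ}.
We conclude by applying Theorem \ref{thm:family} with $\cF=\{Y\}$.
\qed\\

\noindent
\textbf{Proof of Theorem \ref{thm:tangents}.}
For positive integers $k$ and $m$, consider the set
\[
 E_{k,m}:=\{x\in X\,:\,\Dist((\lam X,x),(\lam'X,x))\le1/k\ \text{ for all }\lam,\lam'\ge m\}.
\]
It is closed, because $x\mapsto(\lam X,x)$ is continuous.

Suppose that $X$ has a unique tangent at $x_0$, and that for every $k$ the point $x_0$ is in the interior of some $E_{k,m}$.
Given $k$, take such an $m$. Let $U\subset E_{k,m}$ be an open neighborhood of $x_0$ on which $\Dist((mX,x),(mX,x_0))<1/k$. Then
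\[
 \Dist((\lam X,x),T_{x_0}X)<3/k,\qquad\text{for all }x\in U\text{ and all }\lam\ge m .
\]
For large $k$, Theorem \ref{thm:model} applies with $Y=T_{x_0}X$. Hence $x_0$ is a manifold point of dimension $\dim T_{x_0}X$.

Under the assumption of (ii), this argument applies to every $x_0$.
As for (i), a point with a unique tangent belongs, for every $k$, to some $E_{k,m}$.
If it is not a manifold point, it therefore lies on the boundary of one of the closed sets $E_{k,m}$.
The union of these boundaries is meager.
The last claim of (i) follows from Baire's theorem, since the set of manifold points is open.
\qed\\

\noindent
\textbf{Proof of Corollary \ref{cor:bilip}.}
Let $\eps_1$ be the constant in the proof of Theorem \ref{thm:main}, and fix $o\in X$.
A $(1+\eps)$-biLipschitz map changes distances in a ball of radius $R$ by at most $2\eps R$.
So, if $\eps$ is small in terms of $\eps_1$, every point of $X$ belongs to one of the closed sets
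\[
 E_m:=\{x\in X\,:\,\Dist((\lam X,x),(\lam X,o))\le\eps_1/3\ \text{ for all }\lam\ge m\}.
\]
By Baire's theorem, some $E_m$ has nonempty interior $U$.
On $U$ condition \eqref{eq:almosthom} holds with $\eps_1$, so $U$ is a manifold by the proof of Theorem \ref{thm:main}.
Since all points of $X$ have homeomorphic neighborhoods, $X$ is a manifold.
\qed\\

Our results identify the local topology of $X$. They do not compare its distance with that of the model.
In Example \ref{ex:horn} the models have different dimensions, and we do not know whether this is the only obstruction to letting the model depend on the point.

\begin{question}
\begin{itemize}
\item[(i)] For which Carnot groups $Y$ is the set $U$ in Theorem \ref{thm:model} locally bi-H\"older equivalent to $Y$ itself, with exponents that tend to one as $\eps\to0$?
\item[(ii)] If all members of $\cF$ have the same dimension, does Theorem \ref{thm:family} remain true when $Y_\lam$ is allowed to depend on $x$?
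\end{itemize}
\end{question}

\end{document}
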